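\documentclass[12pt,centertags]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\kg}{\mathfrak g}
\newcommand{\kh}{\mathfrak h}
\newcommand{\kk}{\mathfrak k}
\newcommand{\kp}{\mathfrak p}
\newcommand{\kt}{\mathfrak t}
\newcommand{\ka}{\mathfrak a}
\newcommand{\km}{\mathfrak m}
\newcommand{\kn}{\mathfrak n}
\newcommand{\kb}{\mathfrak b}
\newcommand{\kq}{\mathfrak q}
\newcommand{\ku}{\mathfrak u}
\newcommand{\mO}{\mathcal O}
\newcommand{\mP}{\mathcal P}
\newcommand{\mD}{\mathcal D}
\newcommand{\mM}{\mathcal M}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\As}{As}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\gr}{gr}
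\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Geometric quantization for the tempered spectrum]
{Geometric quantization for noncompact groups: the tempered spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that quantization commutes with reduction for every series of
tempered representations of a real reductive group, relative to a reductive
subgroup, when the moment map is proper modulo the subgroup. This expresses
the multiplicities of continuous spectra as Riemann-Roch numbers.
\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}\label{s0}

In this paper we prove a Guillemin-Sternberg formula for the multiplicities
of a continuous spectrum. The symplectic manifolds are the regular semisimple
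coadjoint orbits of a real reductive group. They are reduced by a noncompact
subgroup, whose action need not be proper. We obtain Kirillov's restriction
rule for all series of tempered representations, under an analogue of the
properness assumption in Vergne's conjecture \cite{Ve07}, \cite{MZ}.

Let $H^\C\subset G^\C$ be connected complex reductive groups defined over
$\R$, and let $H\subset G$ be the identity components of their groups of real
points. Fix a Cartan involution $\theta$ of $G$ which preserves $H$. It gives
maximal compact subgroups $K_H\subset K$, decompositions $\kg=\kk\oplus\kp$
and $\kh=\kk_H\oplus\kp_H$, and compact forms $H_u\subset G_u$. Let
$\pr:\kg^*\to\kh^*$ be the restriction map, with kernel $\kh^\perp$.

If $\beta$ acts on a vector space $V$, let $|V|_\beta$ be the sum of the
absolute values of its eigenvalues. Except in Theorem \ref{t0.3}, we assume that
\begin{align}\label{0.1}
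|\kg^\C|_\beta>2\,|\kh^\C|_\beta\quad\text{for }0\neq\beta\in\kh_u .
\end{align}
This is the strict form of the temperedness criterion of Benoist-Kobayashi
\cite{BK} for $G^\C/H^\C$. In branching problems it will hold automatically.

Let $TA$ be a $\theta$-stable Cartan subgroup of $G$, with $T\subset K$ and
$A\subset\exp\kp$. Let $MAN$ be a parabolic subgroup such that $MA$ is the
centralizer of $A$. We regard the weights of $T$ as elements of $\kt^*$. Let
$\lambda\in\kt^*$ be regular for the roots of $\km$. It defines positive roots
of $\km$, and we denote by $\rho_c$, $\rho_n$ the half sums of the compact and
of the noncompact ones. Let $\chi$ be a character of $T$ of weight
$\lambda+\rho_n-\rho_c$. Let $\delta_\chi$ be the discrete series
representation of $M$ with Harish-Chandra parameter $\lambda$ whose lowest
$M\cap K$-type has highest weight $\chi$. Set
\begin{align}\label{0.2}
\pi(\chi,\nu)=\Ind_{MAN}^G\big(\delta_\chi\otimes e^{i\nu}\big),\quad\nu\in\ka^*.
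\end{align}
We call this family the \emph{series} $\chi$. The Plancherel measure $d\pi$ of
$G$ is carried by these series, and on each of them it is equivalent to the
Lebesgue measure in $\nu$. We call $\nu$ \emph{regular} if its centralizer is
$MA$. In this case $\pi(\chi,\nu)$ is irreducible.

For $\lambda'\in\kt^*$ in the chamber of $\lambda$ and $\nu$ regular, set
\begin{align}\label{0.3}
\mO=G\cdot(\lambda'+\nu)\simeq G/TA,\qquad L=G\times_{TA}(\chi\otimes1).
\end{align}
Let $\omega$ be the Kirillov-Kostant form of $\mO$. The moment map for $H$ is
$\mu=\pr|_\mO$. When $\lambda'=\lambda$, $\mO$ is the orbit attached to
$\pi(\chi,\nu)$, and the shift $\rho_n-\rho_c$ in $L$ is the half-form
correction. Let $\As(\mO)$ be the set of limits of sequences $t_j\xi_j$, with
$\xi_j\in\mO$ and $t_j\to0^+$. It is a closed cone of nilpotent elements.

\medskip
\noindent{\bf Fundamental Assumption} (on the series $\chi$). For the orbits
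\eqref{0.3}, every element of $\As(\mO)\cap\kh^\perp$ has $0$ in the closure of
its $H$-orbit.
\medskip

For compact $H$ this says that $\As(\mO)\cap\kh^\perp=\{0\}$, which makes $\mu$
proper. In general it is a properness condition modulo $H$, and the fibers of
$\mu$ may be noncompact.

Fix a small $\varepsilon>0$. We call $(\lambda',\nu)$ a \emph{regular pair} if
$\nu$ is regular, $\lambda'$ is rational, $|\lambda'-\lambda|<\varepsilon$, and
$0$ is a regular value of $\mu$. Such pairs exist, by Sard's theorem for the
semialgebraic map $G\times\kh^\perp\to\kg^*$. One may take $\lambda'=\lambda$
when $0$ is already a regular value. Otherwise the passage to $\lambda'$ is the
usual shift desingularization \cite{MS}.

\begin{thm}\label{t0.1}
Suppose that the series $\chi$ satisfies the Fundamental Assumption.

a) For a regular pair, $H$ acts properly on $\mu^{-1}(0)$, and
$\mO_0=\mu^{-1}(0)/H$ is a compact symplectic orbifold.

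b) The index of the Spin$^c$ Dirac operator of $\mO_0$, defined by a compatible
almost complex structure and twisted by $L_0=L|_{\mu^{-1}(0)}/H$, is the same
for all regular pairs.
\end{thm}

We denote this index by $Q(\mO_0,L_0)$. Our main result is the following.

\begin{thm}\label{t0.2}
There is a decomposition $L^2(G/H)\simeq\int^\oplus m(\pi)\,\pi\,d\pi$. If the
series $\chi$ satisfies the Fundamental Assumption, then for almost every
$\nu\in\ka^*$,
\begin{align}\label{0.4}
m\big(\pi(\chi,\nu)\big)=Q(\mO_0,L_0).
\end{align}
\end{thm}

Now let $\pi$, $\sigma$ be representations of the form \eqref{0.2} of $G$, $H$,
with orbits $\mO_\pi$, $\mO_\sigma$. The reduction of
$\mO_\pi\times(-\mO_\sigma)$ by the diagonal subgroup $H\subset G\times H$ is
\begin{align}\label{0.5}
\mO_\pi/\!\!/\mO_\sigma=\big(\mO_\pi\cap\pr^{-1}(\mO_\sigma)\big)/H .
\end{align}
Let $Q(\mO_\pi/\!\!/\mO_\sigma)$ be the corresponding index.

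\begin{thm}\label{t0.3}
Suppose that $\kh$ contains no nonzero ideal of $\kg$. Consider a series of $G$
such that, for its orbits \eqref{0.3}, every $\xi\in\As(\mO)$ with $\pr\xi$
nilpotent has $0$ in the closure of its $H$-orbit. Then for almost every $\pi$
in this series,
\begin{align}\label{0.6}
\pi|_H\simeq\int_{\widehat H}^\oplus Q(\mO_\pi/\!\!/\mO_\sigma)\,\sigma\,d\sigma ,
\end{align}
where $d\sigma$ is the Plancherel measure of $H$.
\end{thm}

When $A$ is trivial, the series is a single discrete series representation, and
\eqref{0.6} holds for it.

Recall that $G/H$ is \emph{real spherical} if a minimal parabolic subgroup of
$G$ has an open orbit on it.

\begin{cor}\label{t0.4}
If $G/H$ is real spherical and satisfies \eqref{0.1}, then \eqref{0.4} holds for
every series. If $(G\times H)/H$ is real spherical and $\kh$ contains no nonzero
ideal of $\kg$, then \eqref{0.6} holds for almost every tempered $\pi$.
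\end{cor}

The second case is that of the pairs with finite multiplicities \cite{KO},
\cite{KM}. Examples are $(U(p+1,q),U(p,q))$, $(SO_0(p+1,q),SO_0(p,q))$,
$(Sp(p+1,q),Sp(p,q)\times Sp(1))$ and $(SO^*(2n+2),SO^*(2n)\times SO(2))$. As a
simple illustration, let $H=SL_2(\R)$ be diagonal in $G=H\times H$, and let all
orbits be hyperbolic and generic. Then \eqref{0.5} consists of two points with
stabilizer $\{\pm1\}$. We recover the classical fact that the principal series of
the right parity occurs twice in a tensor product of two principal series
representations.

\begin{rem}\label{t0.5}
For a compact group acting on a compact manifold, the conjecture of
Guillemin-Sternberg \cite{GS} was proved in general by Meinrenken \cite{Me} and
Meinrenken-Sjamaar \cite{MS}; see also Tian-Zhang \cite{TZ}. Ma-Zhang \cite{MZ}
proved Vergne's conjecture on proper moment maps. Hochs-Landsman \cite{HoL} and
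Mathai-Zhang \cite{MaZ} studied proper cocompact actions.

For coadjoint orbits and compact $H$, formulas of the type \eqref{0.6} are due to
Paradan \cite{P03}, Duflo-Vergne \cite{DV} and Hochs-Song-Yu \cite{HSY}. For
noncompact $H$, Paradan \cite{P19} proved such a formula when $\pi$ is in the
discrete series and $\pi|_H$ is admissible. In all these cases the spectrum is
discrete and $\As(\mO_\pi)\cap\kh^\perp=\{0\}$. The last condition gives
$|\xi|\leqslant C|\pr\xi|$ on $\As(\mO_\pi)$, and so implies the condition on
this cone in Theorem \ref{t0.3}. For continuous spectra, asymptotic forms of the
orbit method were obtained by Harris-Oshima \cite{HO} and Nelson-Venkatesh
\cite{NV}.

Formula \eqref{0.6} is exact, and both $\pi$ and $\sigma$ may belong to
continuous series. We do not treat nonreductive subgroups, or series for which
the Fundamental Assumption fails.
\end{rem}

Let us describe the proof of Theorem \ref{t0.2}.

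Following Sakellaridis-Venkatesh \cite{SV}, we identify $m(\pi)$ with the rank of
the period form $\int_H\la\pi(h)u,v\ra dh$. This form is defined on the
$\kh$-coinvariants of the Harish-Chandra module. To compute the coinvariants, we
give $\mO$ the K\"ahler structure induced by Kronheimer's hyperk\"ahler metric,
as in the work of Vergne \cite{Ve95} and Bielawski \cite{Bie} on the
Kostant-Sekiguchi correspondence. Then $\mO_0$ becomes a projective orbifold. By
letting $\nu$ tend to infinity and using Teleman's theorem \cite{Te}, we find
that the coinvariants have dimension $\dim H^0(\mO_0,L_0)=Q(\mO_0,L_0)$. Thus
$m\leqslant Q$.

The main point is to show that the period form has no radical on the
coinvariants. We replace $\lambda$ by $\lambda+p\lambda'$, and write $m_p$, $Q_p$
for the corresponding rank and index. The $H$-invariant twisted differential
operators on the flag variety carry the radical for $p=0$ into the radical for
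$p>0$. As in the theory of quantized Hamiltonian reduction (cf. \cite{BPW}),
their symbols are sections of powers of an ample line bundle on $\mO_0$. With
$2d=\dim\mO_0$, we deduce that for some $c>0$,
\begin{align}\label{0.7}
m_0<Q_0\quad\Longrightarrow\quad m_p\leqslant Q_p-c\,p^d
\ \text{ for infinitely many }p .
\end{align}
On the other hand, a computation with coherent states gives
\begin{align}\label{0.8}
m_p\geqslant Q_p-o(p^d).
\end{align}
Hence $m_0=Q_0$. In this way the exact formula follows from the leading term of
the semiclassical asymptotics.

Section \ref{s1} deals with periods. In Section \ref{s2} we study the geometry of
$\mO_0$. Sections \ref{s3} and \ref{s4} contain the proofs of \eqref{0.7} and
\eqref{0.8}. In Section \ref{s5} we deduce the results stated above.

\subsection{Notation}
We identify $\kg$ with $\kg^*$ by a $G$-invariant and $\theta$-invariant form
which is positive on $\kk$ and negative on $\kp$. Then $\pr$ is the orthogonal
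projection $\kg^\C\to\kh^\C$. Norms on $\kg^\C$ are $G_u$-invariant. The base
point of a symmetric space is denoted by $o$. The letters $c$, $C$ denote positive
constants. Orbifolds are allowed to have nontrivial generic stabilizers.

\section{Multiplicities and periods}\label{s1}

In this section we express $m(\pi)$ as the rank of a Hermitian form, and we
record two properties of this form.

Let $\Xi$ be the Harish-Chandra function of $G$. For $\beta\in\kp_H$,
$\Xi(e^\beta)$ is bounded by a polynomial times $\exp(-\frac14|\kg|_\beta)$. The
density of the Haar measure of $H$ in polar coordinates is
$O(\exp(\frac12|\kh|_\beta))$. So by \eqref{0.1}, for some $\delta>0$,
\begin{align}\label{1.1}
\int_H\Xi(h)^{1-\delta}e^{\delta d(o,ho)}\,dh<\infty .
\end{align}
By \cite{CHH}, there is a norm $\|u\|_*=C\|(1+\Omega_K)^nu\|$, with $\Omega_K$ the
Casimir operator of $K$, such that for all tempered $\pi$ and smooth vectors $u,v$,
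\begin{align}\label{1.2}
|\la\pi(g)u,v\ra|\leqslant\Xi(g)\,\|u\|_*\|v\|_* .
\end{align}
Therefore the Hermitian form
\begin{align}\label{1.3}
\mP_\pi(u,v)=\int_H\la\pi(h)u,v\ra\,dh
\end{align}
is continuous for $\|\cdot\|_*$. It has the same rank on the smooth vectors and
on the Harish-Chandra module $V$ of $\pi$. It descends to the coinvariants
\begin{align}\label{1.4}
V_\kh=V/\kh V=(V/\kp_HV)^{K_H}.
\end{align}
The next result is the real case of \cite[Theorem 6.2.1]{SV}.

\begin{prop}\label{t1.1}
We have $L^2(G/H)\simeq\int^\oplus(\rk\mP_\pi)\,\pi\,d\pi$.
\end{prop}

\begin{proof}
For $f\in C_c^\infty(G)$, set $f^H(gH)=\int_Hf(gh)dh$. Define an operator $S_\pi$
by $\la S_\pi u,v\ra=\mP_\pi(\pi(f)^*u,\pi(f)^*v)$. By \eqref{1.2} and the
Plancherel formula, its trace norm is integrable in $\pi$, and
\[
\la g\cdot f^H,f^H\ra=\int\tr\big[\pi(g)S_\pi\big]\,d\pi .
\]
This function of $g$ is positive definite, so $S_\pi\geqslant0$ almost everywhere.
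Letting $f$ run over a countable dense set, we get $\mP_\pi\geqslant0$ almost
everywhere. Let $W_\pi$ be the Hilbert space defined by $\mP_\pi$. The formula
shows that $f^H\mapsto(\pi(f))_\pi$ extends to an equivariant isometry of
$L^2(G/H)$ into $\int^\oplus\pi\otimes\overline{W_\pi}\,d\pi$. The image is closed
and invariant, hence decomposable. Its fibers contain the elements $\pi(f)$, which
are dense. So the isometry is onto.
\end{proof}

\begin{lemma}\label{t1.2}
The rank of $\mP_{\pi(\chi,\nu)}$ equals its supremum over $\ka^*$ for almost every
$\nu$. On an affine line in $\ka^*$, it equals its supremum over that line outside
a countable set.
\end{lemma}

\begin{proof}
Use the compact picture of \eqref{0.2}. For fixed $K$-finite vectors, the matrix
coefficient is holomorphic in $\nu$, and is
$O(\Xi(g)e^{|\mathrm{Im}\,\nu|d(o,go)})$. By \eqref{1.1}, all minors of
$\mP_{\pi(\chi,\nu)}$ are real analytic in $\nu$.
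\end{proof}

\begin{lemma}\label{t1.3}
Let $\pi,\pi'$ be irreducible tempered representations, with Harish-Chandra
modules $V,V'$. Let $F$ be a finite dimensional $G^\C$-module, let $f\in F^H$, and
let $D:F\otimes V\to V'$ be a $(\kg,K)$-map. Then $v\mapsto D(f\otimes v)$ sends
the radical of $\mP_\pi$ into the radical of $\mP_{\pi'}$.
\end{lemma}

\begin{proof}
For $w'\in V'$, $\ell=\la D(\cdot),w'\ra$ is a $K$-finite functional on
$F\otimes V$. The analytic functions $\la\pi'(g)D(f\otimes v),w'\ra$ and
$\ell(gf\otimes\pi(g)v)$ have the same Taylor series at $1$, so they coincide.
There is $w\in V$ with $\ell(f\otimes\cdot)=\la\cdot,w\ra$. Since $H$ fixes $f$,
we get $\mP_{\pi'}(D(f\otimes v),w')=\mP_\pi(v,w)$.
\end{proof}

\section{The reduced space as a projective orbifold}\label{s2}

In Sections \ref{s2}--\ref{s4} we fix a series $\chi$ satisfying the Fundamental
Assumption, and a regular pair $(\lambda',\nu)$.

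In Section \ref{s2.1} we put a K\"ahler structure on $\mO$. In Section \ref{s2.2}
we draw two consequences from the Fundamental Assumption. In Section \ref{s2.3} we
prove Theorem \ref{t0.1}a), and in Section \ref{s2.4} we compute the index by a
Koszul complex.

\subsection{A K\"ahler structure on the orbit}\label{s2.1}

Choose $\lambda''\in\kt^*$ very close to $\lambda'$ and orthogonal to no root of
$\kt\oplus\ka$ other than those which vanish on $\kt$. As $\varepsilon$ is small, a
root which is positive on $\lambda''$ is nonnegative on $\lambda$ and $\lambda'$.
Let $\kq=\kg_1\oplus\ku$ be the $\theta$-stable parabolic subalgebra of $\kg^\C$
in which $\kg_1$ is the centralizer of $\kt$ and the roots of $\ku$ are negative on
$\lambda''$. Choose a Borel subalgebra $\kb=(\kt\oplus\ka)^\C\oplus\kn$ contained
in $\kq$. Let $Z=G^\C/B$ be the flag variety, and let $\Sigma\subset Z$ be the
$K^\C$-orbit of $\kb$.

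Let $G_\nu$, $B_\nu$, $\kn_\nu$ be the centralizers of $\nu$ in $G^\C$, $B$, $\kn$.
They are $\theta$-stable. Since $\operatorname{ad}\nu$ is invertible on
$\kn/\kn_\nu$, we have
\begin{align}\label{2.1}
X:=G^\C\times_B(\nu+\kn)\simeq G^\C\times_{B_\nu}(\nu+\kn_\nu).
\end{align}
The natural map $z:X\to\kg^\C$ is projective and birational onto its image. For
sufficiently divisible $p$, the weight $p\lambda'$ defines a line bundle $E_p$ on
$Z$. It is dominant, and its pull-back to $X$ is ample if $p>0$.

We use the following results of Kronheimer \cite{Kr}, Biquard \cite{Biq} and
Kovalev \cite{Kov}; see also \cite[\S2.2]{Bie}. Consider the $\kg_u$-valued
solutions $(T_0,T_1,T_2,T_3)$ of Nahm's equations on $[0,\infty)$ with limit
$(0,\lambda',i\nu,0)$. Their gauge classes form a hyperk\"ahler manifold, with
K\"ahler structures $(J_j,\omega_j)$, $j=1,2,3$. The group $G_u$ acts on it with
moment maps $T_j(0)$. Write $(T_1(0),T_2(0),T_3(0))=(a_1,ia_2,ia_3)$. With suitable
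signs for the $J_j$, the following holds.
\begin{enumerate}
\item[(i)] For $J_1$, the manifold is $X$. The constant solution is $[1,\nu]$, and
$z=a_2+ia_3$ is the holomorphic moment map.
\item[(ii)] For $J_3$, the map $\xi=a_1+a_2$ is a biholomorphism onto
$G^\C\cdot(\lambda'+\nu)$, and $\omega_1$ is the real part of the Kirillov-Kostant
form.
\end{enumerate}
Nahm's equations also show that
\begin{align}\label{2.2}
|a_j|^2-|a_k|^2\ \text{ is constant on }X .
\end{align}
A class in $H^2_{G_u}(X,\R)$ is determined by its value at the point $[1,\nu]$,
which is fixed by a maximal torus. Hence
\begin{align}\label{2.3}
p\,(\omega_1,a_1)\ \text{ represents the equivariant class }2\pi c_1(E_p).
\end{align}

The involution $\iota$ which sends $(T_j)$ to
$(\theta T_0,\theta T_1,-\theta T_2,-\theta T_3)$ is an isometry and is
$J_1$-holomorphic (cf. \cite[\S3.2]{Bie}). Let $Y$ be the component of its fixed
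set which contains $[1,\nu]$. On $Y$ we have $a_1\in\kk$ and $a_2,a_3\in\kp$. In the
picture (ii), $\iota$ is the conjugation with respect to $\kg$. So
\begin{align}\label{2.4}
\xi:(Y,\omega_1)\longrightarrow(\mO,\omega)
\end{align}
is a $K$-equivariant symplectomorphism. In the picture (i), we have
$z\circ\iota=-\theta z$. As $z$ is birational onto its image, $\iota$ acts on the
right side of \eqref{2.1} by $[g,x]\mapsto[\theta g,-\theta x]$. Therefore
\begin{align}\label{2.5}
Y=K^\C\times_{B_\nu\cap K^\C}(\nu+\kn_\nu\cap\kp^\C)
=\{(\kb',z)\in X:\ \kb'\in\Sigma,\ z\in\kp^\C\}.
\end{align}
Indeed, the middle variety is closed, connected, fixed by $\iota$, and of dimension
$\dim Z$. The variety on the right contains it, and is irreducible of the same
dimension.

Thus $Y$ carries an action of $G$, by \eqref{2.4}, and an action of $K^\C$, by
\eqref{2.5}. They agree on $K$. The manifold $Y$ retracts $K$-equivariantly onto
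$K/T$. So $L$, as a $K$-equivariant line bundle, is the holomorphic line bundle on
\eqref{2.5} defined by $\chi$.

\subsection{Two properness statements}\label{s2.2}

Set $r=1+|a_1|+|a_2|+|a_3|$ on $Y$. By \eqref{2.2}, $r$ is comparable to $1+|\xi|$
and to $1+|z|$. It is a proper function.

Fix $y\in Y$. The K\"ahler form $\omega_3$ defines a Kempf-Ness function on
$G^\C/G_u$, which we restrict to $G/K$. Similarly, $\omega_1$ defines a Kempf-Ness
function on $K^\C/K$. Let $\Phi$ be either of them. It is convex, and its gradient
at $x=gK$ is identified with $a_3(g^{-1}y)$, respectively $a_1(g^{-1}y)$. The
gradient of its restriction to $H/K_H$, respectively $K_H^\C/K_H$, is obtained by
applying $\pr$. Write $r(x)=r(g^{-1}y)$. By \eqref{2.2},
\begin{align}\label{2.6}
c\,r(x)-C\leqslant|\nabla\Phi(x)|\leqslant r(x).
\end{align}

\begin{lemma}\label{t2.1}
For all $x,x_0$, with constants independent of $y$,
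\begin{align}\label{2.7}
\Phi(x)-\Phi(x_0)\geqslant c\,r(x)-C\,r(x_0)\big(1+d(x,x_0)\big).
\end{align}
\end{lemma}

\begin{proof}
The maps $\xi$ and $z$ are equivariant for linear actions, so $r$ varies by a
bounded factor on unit balls. By \eqref{2.6}, the descending gradient line from
$x$ contains a point $x'$ with $d(x,x')\leqslant1$ and
$\Phi(x)\geqslant\Phi(x')+c\,r(x)-C$. By convexity,
$\Phi(x')\geqslant\Phi(x_0)-r(x_0)d(x',x_0)$.
\end{proof}

\begin{prop}\label{t2.2}
On $Y$ we have $|\pr a_1|+|\pr a_2|+|\pr a_3|\geqslant c\,r-C$.
\end{prop}

\begin{proof}
Otherwise there are points $y_j$ with $r_j=r(y_j)\to\infty$ at which the left side
is $o(r_j)$. We may assume that $\xi(y_j)/r_j$ tends to some
$\xi_\infty\in\As(\mO)\cap\kh^\perp$. By the Fundamental Assumption and the real
Hilbert-Mumford criterion \cite{Bir}, there is a unit vector $\beta\in\kp_H$ such
that $e^{-s\beta}\xi_\infty\to0$ exponentially. Let $\Phi_j$ be the function on
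$G/K$ attached to $y_j$. Apply \eqref{2.7} with $x=o$ and $x_0=e^{s\beta}o$. For a
fixed large $s$ and all large $j$, we get $\Phi_j(o)-\Phi_j(x_0)\geqslant cr_j/2$.
But by convexity this difference is at most $s|\pr a_3(y_j)|=o(r_j)$.
\end{proof}

Let $\mathcal A\subset\kp^\C$ be the set of $K^\C$-conjugates of the nilpotent
elements of $\kq\cap\kp^\C$.

\begin{prop}\label{t2.3}
If $z_\infty\in\mathcal A$ and $\pr z_\infty=0$, then $0$ is in the closure of
$K_H^\C\cdot z_\infty$.
\end{prop}

\begin{proof}
Let $K_1\subset K^\C$ be the connected group with Lie algebra $\kg_1\cap\kk^\C$. By
\eqref{2.5}, $z(Y)$ contains $K_1\cdot\nu+\ku\cap\kp^\C$. Now $\nu$ is a regular
semisimple element of $\kg_1\cap\kp^\C$. By Kostant-Rallis \cite{KR}, the quotient
map of this $K_1$-module is flat, and its fiber through $\nu$ is $K_1\cdot\nu$.
So its nilpotent cone is the limit of the sets $tK_1\cdot\nu$ as $t\to0$ in $\C$.
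Hence, if $z_\infty\neq0$, after rescaling it we can find $y_j\in Y$ with
$r_j=r(y_j)\to\infty$ and $z(y_j)/r_j\to z_\infty$. Let $\Phi_j$ be the function
on $K^\C/K$ attached to $y_j$, with $\Phi_j(o)=0$.

Suppose that $K_H^\C\cdot z_\infty$ stays away from $0$, and fix $R>0$. On the ball
of radius $R$ about $o$ in $K_H^\C/K_H$, for large $j$, we have $r\geqslant cr_j$
and $\pr z=o(r_j)$. By Proposition \ref{t2.2}, $|\pr a_1|\geqslant c_1r_j$ there,
with $c_1$ independent of $R$. So the ball contains a point $x_j$ with
$\Phi_j(x_j)\leqslant-c_1Rr_j$.

Since $z_\infty$ is nilpotent, there is a geodesic ray $\gamma$ from $o$ in
$K^\C/K$ such that $\limsup_jr(\gamma(s))/r_j\leqslant Ce^{-cs}$. Integrate
\eqref{2.6} along $\gamma$, and then use convexity at $\gamma(s)$. This gives
\[
\liminf_j\Phi_j(x_j)/r_j\geqslant-C/c-Ce^{-cs}(s+R).
\]
Letting $s\to\infty$ we get $c_1R\leqslant C/c$, which is false for large $R$.
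\end{proof}

\subsection{Proof of Theorem \ref{t0.1}a)}\label{s2.3}

Set
\begin{align}\label{2.8}
Y_H=\{y\in Y:\pr z=0\},\qquad Y_0=\{y\in Y_H:\pr a_1=0\}.
\end{align}
The set $Y_0$ is compact by Proposition \ref{t2.2}. Let $Y^{ss}$ be the semistable
set for $K_H^\C$ and the ample bundles $E_p$, and let $Y_H^{ss}=Y_H\cap Y^{ss}$.

\begin{prop}\label{t2.4}
a) We have $\mu^{-1}(0)=H\times_{K_H}Y_0$ and $Y_H^{ss}=K_H^\C\times_{K_H}Y_0$.

b) The points of $Y_H^{ss}$ have finite stabilizers in $H^\C$, and are semistable
for the action of $H^\C$ on $X$. The map $\pr z:Y\to\kp_H^\C$ is a submersion at
these points.
\end{prop}

\begin{proof}
Since $0$ is a regular value, no nonzero element of $\kh$ fixes a point of
$\mu^{-1}(0)$. Let $\xi(y)\in\mu^{-1}(0)$. Then $\Phi$ has positive definite
Hessian on $H/K_H$. If it had no minimum, it would be nonincreasing along a ray
$e^{s\beta}o$. By \eqref{2.7}, $e^{-s\beta}\xi(y)$ would grow at most linearly. It
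would then converge to a point of the closed set $\mu^{-1}(0)$ fixed by $\beta$,
which is impossible. So $\Phi$ has a unique critical point on $H/K_H$, and it is
nondegenerate. This proves the first equality in a).

Let $y\in Y_0$. The centralizer of $\xi(y)$ in $\kh^\C$ is zero, so the stabilizer
of $y$ in $H_u$ is finite. The moment map $\pr a_1$ of $H_u$ vanishes at $y$.
Hence the stabilizer of $y$ in $H^\C$ is finite, and the Kempf-Ness function on
$H^\C/H_u$ has a minimum at $o$. By \eqref{2.3} and the Hilbert-Mumford criterion,
$y$ is $H^\C$-semistable. The holomorphic moment map $\pr z:X\to\kh^\C$ is a
submersion at $y$. Taking $\iota$-invariant parts, we see that so is
$\pr z:Y\to\kp_H^\C$. Thus b) holds on $K_H^\C\cdot Y_0$, and this set lies in
$Y_H^{ss}$.

Conversely, let $y\in Y_H^{ss}$, and consider $\Phi$ on $K_H^\C/K_H$. If its
gradient were bounded away from $0$, it would have negative asymptotic slope along
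some ray. By \eqref{2.7}, $z$ would be bounded along this ray, so the corresponding
path in $Y$ would converge. By \eqref{2.3}, the slope is then the Hilbert-Mumford
weight, and $y$ would be unstable. So $\pr a_1$ tends to $0$ along a sequence in
$K_H^\C\cdot y$. By Proposition \ref{t2.2}, this sequence accumulates at a point
of $Y_0$. That point has finite stabilizer, so it cannot lie in the boundary of
the orbit. Hence the orbit meets $Y_0$. The strict convexity of $\Phi$ now gives
the second equality in a).
\end{proof}

By Proposition \ref{t2.4} and \eqref{2.4}, $H$ acts properly on $\mu^{-1}(0)$, and
\begin{align}\label{2.9}
\mO_0=Y_0/K_H=Y_H^{ss}/K_H^\C
\end{align}
as symplectic orbifolds. This proves Theorem \ref{t0.1}a). It also makes $\mO_0$ a
projective orbifold, of dimension $d=\frac12\dim\mO-\dim H$ if it is not empty.

From now on, $p\geqslant0$ runs over the multiples of a fixed integer, chosen so
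that $E_p$ is defined and all stabilizers in \eqref{2.9} act trivially on it. Set
$\lambda_p=\lambda+p\lambda'$, and let $\chi_p$ be the character of $T$ which
defines $L\otimes E_p$. Let $Q_p$ be the Euler characteristic of $L_0\otimes E_p$
on $\mO_0$. Then $Q_0$ is the index in Theorem \ref{t0.1}b).

Let $\mO_0'\subset\mO_0$ be the open set where the stabilizer has locally constant
order and acts trivially on $L_0$. The sheaf of sections of $L_0$ on the underlying
variety of $\mO_0$ has generic rank $1$ on the components meeting $\mO_0'$, and
vanishes on the others. By \eqref{2.3} and the asymptotic Riemann-Roch formula,
\begin{align}\label{2.10}
Q_p=p^d\vol(\mO_0')+o(p^d),
\end{align}
where volumes are taken for the form $(\omega/2\pi)^d/d!$.

\subsection{The Koszul complex}\label{s2.4}

The components of $\pr z$ define a Koszul complex
$\Lambda^\bullet\kp_H^\C\otimes L\otimes E_p$ on $Y$.

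\begin{prop}\label{t2.5}
We have $H^j(Y,L\otimes E_p)=0$ for $j>0$. The complex
\begin{align}\label{2.11}
\big(\Lambda^\bullet\kp_H^\C\otimes H^0(Y,L\otimes E_p)\big)^{K_H}
\end{align}
has homology only in degree $0$. This homology is $H^0(\mO_0,L_0\otimes E_p)$, and
its dimension is $Q_p$.
\end{prop}

\begin{proof}
By \eqref{2.5}, the canonical bundle $K_Y$ has weight $2\rho_n-2\rho_c$. So
$L\otimes E_p\otimes K_Y^{-1}$ has weight $(\lambda_p-\rho_c-\rho_n)+2\rho_c$.
Since $\lambda_p$ is regular and integral for $\km$, this is strictly dominant for
$\km\cap\kk$. The variety $K^\C/(G_\nu\cap K^\C)$ is affine, so this line bundle
is ample. As $z$ is projective, the relative Kodaira vanishing theorem gives the
first assertion.

We now use the quantization theorem of Teleman \cite{Te}, in the form given in
\cite{HL} for smooth varieties which are projective over an affine variety. Each
unstable stratum of $Y$ has a one-parameter subgroup $\beta$ of $K_H^\C$, and a
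set of $\beta$-fixed points $y$ at which the ample bundle has negative weight. Let
$T^\pm$ be the positive and negative weight parts of $T_yY$. The theorem says that
an equivariant vector bundle has the same invariant cohomology on $Y$ and on
$Y^{ss}$ if its weights at these points are less than
\begin{align}\label{2.12}
|T^-|_\beta-\tfrac12|\kk_H^\C|_\beta .
\end{align}

For $\gamma\in\kt^*$, let $w(\gamma)$ be the weight of $\beta$ at $y$ on the line
bundle of weight $\gamma$, extended linearly in $\gamma$. Then $w(\lambda')<0$, so
$w(\lambda_p)\leqslant\varepsilon|\beta|$. The weight of $K_Y$ at $y$ is
$|T^-|_\beta-|T^+|_\beta$. So the weights of the Koszul complex at $y$ are at most
\begin{align}\label{2.13}
\varepsilon|\beta|+\tfrac12\big(|T^-|_\beta-|T^+|_\beta\big)+\tfrac12|\kp_H^\C|_\beta .
\end{align}
The space $T_yY$ is Lagrangian in $T_yX$, and $T_yX$ has the same nonzero weights
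as $\kg^\C$. Hence $|T^+|_\beta+|T^-|_\beta=\frac12|\kg^\C|_\beta$. It follows that
\eqref{2.12} exceeds \eqref{2.13} by
\[
\tfrac14|\kg^\C|_\beta-\tfrac12|\kh^\C|_\beta-\varepsilon|\beta| .
\]
By \eqref{0.1}, this is positive for small $\varepsilon$, uniformly in $\beta$.

Thus \eqref{2.11} computes the invariant hypercohomology of the Koszul complex on
$Y^{ss}$. By Proposition \ref{t2.4}b), this is $H^\bullet(\mO_0,L_0\otimes E_p)$.
The former lives in cohomological degrees $\leqslant0$ and the latter in degrees
$\geqslant0$. So both are concentrated in degree $0$.
\end{proof}

\section{Coinvariants and translation: proof of \eqref{0.7}}\label{s3}

In Section \ref{s3.1} we degenerate the representations $\pi(\chi_p,\cdot)$ to
$H^0(Y,L\otimes E_p)$. In Section \ref{s3.2} we compute their coinvariants. In
Section \ref{s3.3} we compare the periods for different $p$.

By Lemma \ref{t1.2}, we can fix $\nu_1\in\ka^*$ at which the rank of
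$\mP_{\pi(\chi,\nu_1)}$ is maximal. Set
\begin{align}\label{3.1}
m_p=\sup_{s\in\R}\ \rk\mP_{\pi(\chi_p,\,\nu_1+s\nu)} .
\end{align}
By Proposition \ref{t1.1} and Lemma \ref{t1.2}, $m_0$ is the multiplicity in
$L^2(G/H)$ of almost every representation of the series $\chi$.

\subsection{A degeneration of the standard module}\label{s3.1}

Let $\hbar$ be a variable, and let $\Lambda$ be the localization of $\C[\hbar]$ at
$\hbar=0$. Consider the sheaf of twisted differential operators on $Z$ with
infinitesimal character $\lambda_p+i(\nu_1+\nu/\hbar)$. Let $\mD_p$ be its
$\C[\hbar]$-subalgebra generated by the functions and by $\hbar\kg^\C$. Then
$\mD_p/\hbar\mD_p$ is the sheaf of functions on $X$, and $\hbar U$ reduces to
$i\la z,U\ra$ for $U\in\kg^\C$. For the filtration by order, $\gr\mD_p$ is the
sheaf of functions on $T^*Z$ with coefficients in $\C[\hbar]$.

Consider the standard $K^\C$-equivariant $D$-module attached to the orbit $\Sigma$,
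normalized so that its sections of normal order zero form the line bundle defined
by $\chi_p$. Let $\mM_p$ be the $\mD_p$-submodule generated along $\Sigma$ by this
line bundle, and put $R_p=\Gamma(\Sigma,\mM_p)$. The filtration of $\mM_p$ by
normal order has graded pieces
\begin{align}\label{3.2}
K^\C\times_{B\cap K^\C}\Big(\chi_p\otimes S^n\big(\kp^\C/\kq\cap\kp^\C\big)\Big)[\hbar],
\quad n\geqslant0 .
\end{align}
The elements of $\hbar\kk^\C$ act by zero modulo $\hbar$. So by \eqref{2.5},
$\mM_p/\hbar\mM_p$ is the direct image to $\Sigma$ of the line bundle
$L\otimes E_p$ on $Y$. Also $\mM_p=E_p\otimes\mM_0$.

Let $t\neq0$ be real, with $\nu_1+\nu/t$ regular. The infinitesimal character at
$\hbar=t$ is then dominant and regular. By the duality theorem of \cite{HMSW} and
by \cite[Theorem 6.6.15]{Vo}, the space of global sections of the standard module
is the Harish-Chandra module $V_{p,t}$ of $\pi(\chi_p,\nu_1+\nu/t)$. The
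$\C[\hbar]$-module $H^1(\Sigma,\mM_p)$ has countable dimension, so it has
$(\hbar-t)$-torsion for only countably many $t$. Hence
\begin{align}\label{3.3}
R_p/(\hbar-t)R_p=V_{p,t}\quad\text{for $t$ outside a countable set.}
\end{align}

\begin{lemma}\label{t3.1}
We have $R_p/\hbar R_p=H^0(Y,L\otimes E_p)$. The module $R_p\otimes\Lambda$ is
finitely generated under $\Lambda$ and $\hbar\kg^\C$.
\end{lemma}

\begin{proof}
The weights of $T$ in $\kp^\C/\kq\cap\kp^\C$ are positive on $\lambda''$. So a given
$K$-type occurs in the cohomology of \eqref{3.2} for finitely many $n$ only, and
with finite multiplicity. Thus each $K$-isotypic component of $H^j(\Sigma,\mM_p)$
is finitely generated over $\C[\hbar]$. By Proposition \ref{t2.5},
$H^1(\Sigma,\mM_p/\hbar\mM_p)=0$. Nakayama's lemma gives
$H^1(\Sigma,\mM_p)\otimes\Lambda=0$, and the first assertion follows.

Since $z$ is projective, $H^0(Y,L\otimes E_p)$ is finitely generated over the
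polynomials on $\kp^\C$. Lift a finite dimensional $K$-stable space of generators to
$R_p$, and apply Nakayama's lemma in each isotypic component.
\end{proof}

\subsection{The coinvariants}\label{s3.2}

Set $C_p=\big(R_p/(\hbar\kp_H)R_p\big)^{K_H}$.

\begin{prop}\label{t3.2}
The $\Lambda$-module $C_p\otimes\Lambda$ is free of rank $Q_p$, and
\begin{align}\label{3.4}
C_p/\hbar C_p=H^0(\mO_0,L_0\otimes E_p).
\end{align}
\end{prop}

\begin{proof}
The complex $(\Lambda^\bullet\kp_H^\C\otimes R_p)^{K_H}$ of relative Lie algebra
homology, with differential given by $\hbar\kp_H$, is flat over $\C[\hbar]$. Its
reduction modulo $\hbar$ is \eqref{2.11}. By Proposition \ref{t2.5}, we get
\eqref{3.4}, and $C_p$ has no $\hbar$-torsion. It remains to prove that
$C_p\otimes\Lambda$ is finitely generated.

We work over $\Lambda$. Let $W$ be a finite dimensional $K$-stable space of
generators as in Lemma \ref{t3.1}. It generates a coherent $\mD_p$-submodule $\mM'$
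of the direct image of $\mM_p$ to $Z$, and $\Gamma(Z,\mM')=R_p$. Filter
$\mM'=\mD_pW$ by the order of operators. This filtration is preserved by
$\hbar\kk^\C$. So $\gr\mM'$ is supported on the points $(\kb',z)\in T^*Z$ with
$\kb'\in\overline\Sigma$ and $z\in\kp^\C$. The $K^\C$-orbit of $\kq$ is closed, so
each such $\kb'$ lies in a $K^\C$-conjugate of $\kq$. Hence $z\in\mathcal A$.

The map $T^*Z\to\kg^\C$ is proper. It follows that $\gr R_p$, which is contained in
$\Gamma(Z,\gr\mM')$, is a finitely generated $\Lambda[\kp^\C]$-module supported on
$\mathcal A$. Then $(\gr R_p/\kp_H\gr R_p)^{K_H}$ is finitely generated over
$\Lambda[\kp^\C\cap\ker\pr]^{K_H}$. By Proposition \ref{t2.3}, the homogeneous
invariants of positive degree act nilpotently on it. So it is finitely generated
over $\Lambda$. The same is then true of its quotient $\gr C_p$, and of $C_p$.
\end{proof}

Choose elements $e_{p,j}\in R_p$, $1\leqslant j\leqslant Q_p$, which give a basis of
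$C_p\otimes\Lambda$. They span a free submodule of $C_p$, and the quotient is a
torsion module of countable dimension. By \eqref{1.4} and \eqref{3.3}, they give a
basis of $(V_{p,t})_\kh$ for $t$ outside a countable set. By Lemma \ref{t1.2}, after
enlarging this set, we can also assume that the period form on $V_{p,t}$ has rank
$m_p$. We call $t$ \emph{generic} if both properties hold for all $p$. In particular,
\begin{align}\label{3.5}
m_p\leqslant Q_p .
\end{align}

\subsection{Translation of the radical}\label{s3.3}

Let $I_p$ be the image of $H^0(X,E_p)^{H^\C}$ in $H^0(\mO_0,E_p)$.

\begin{lemma}\label{t3.3}
For $f\in I_p$, there is a $\C[\hbar]$-linear map $D:R_0\to R_p$ which commutes with
$K_H$ and $\hbar\kh$, and which induces multiplication by $f$ on the spaces
\eqref{3.4}. For generic $t$, it sends the radical of the period form on $V_{0,t}$
into the radical of the period form on $V_{p,t}$.
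\end{lemma}

\begin{proof}
Since $E_p$ is dominant, $H^1(T^*Z,E_p)=0$ by \cite{Br}. The filtration by order
gives $H^1(Z,E_p\otimes\mD_0)=0$. So the map
$\Gamma(Z,E_p\otimes\mD_0)\to H^0(X,E_p)$ is onto. Both sides are sums of finite
dimensional $G^\C$-modules, so $f$ lifts to an $H^\C$-invariant section $D$ of
$E_p\otimes\mD_0$. It maps $\mM_0$ to $E_p\otimes\mM_0=\mM_p$, and modulo $\hbar$ it
acts by multiplication. Let $F$ be the finite dimensional $G^\C$-module spanned by
the translates of $D$. The action $F\otimes V_{0,t}\to V_{p,t}$ is a $(\kg,K)$-map,
and Lemma \ref{t1.3} applies.
\end{proof}

\begin{thm}\label{t3.4}
If $m_0<Q_0$, there is $c>0$ such that $m_p\leqslant Q_p-cp^d$ for infinitely many $p$.
\end{thm}

\begin{proof}
Take generic numbers $t_n\to0$. For each $n$, the radical of the period form on
$V_{0,t_n}$ contains a vector $v_n=\sum_jb_{nj}e_{0,j}$ with $\sum_j|b_{nj}|^2=1$. We
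may assume that $b_{nj}\to b_j$. By \eqref{3.4}, $\sum_jb_je_{0,j}$ defines a nonzero
section $s\in H^0(\mO_0,L_0)$.

Fix $p$, and choose $f_1,\dots,f_k\in I_p$ such that $f_1s,\dots,f_ks$ form a basis of
$I_ps$. Let $D_1,\dots,D_k$ be given by Lemma \ref{t3.3}. Their matrices in the bases
$(e_{0,j})$, $(e_{p,j})$ are rational functions of $\hbar$ without pole at $0$. So the
coordinates of $D_lv_n$ in $(V_{p,t_n})_\kh$ converge to those of $f_ls$. For large
$n$, the vectors $D_lv_n$ are therefore independent in $(V_{p,t_n})_\kh$. They lie in
the radical. Hence
\begin{align}\label{3.6}
m_p\leqslant Q_p-\dim(I_ps).
\end{align}

By Proposition \ref{t2.4}b), there is $p_1>0$ such that $I_{p_1}$ has no base point on
$\mO_0$. Since $E_{p_1}$ is ample, $I_{p_1}$ defines a finite map to a projective
space. Take a component of $\mO_0$ on which $s\neq0$. Its image has dimension $d$, so
the forms of degree $k$ in $I_{p_1}$ span a space of dimension at least $ck^d$ on this
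component. Multiplication by $s$ is injective on that space. Thus
$\dim(I_{kp_1}s)\geqslant ck^d$, and we conclude by \eqref{3.6}.
\end{proof}

\section{A semiclassical lower bound: proof of \eqref{0.8}}\label{s4}

Set $\xi_0=\lambda'+\nu$ and $\pi_p=\pi(\chi_p,\nu_1+p\nu)$. In view of \eqref{2.10}
and \eqref{3.1}, the inequality \eqref{0.8} is a consequence of the next result.

\begin{thm}\label{t4.1}
We have $\liminf_{p\to\infty}p^{-d}\rk\mP_{\pi_p}\geqslant\vol(\mO_0')$.
\end{thm}

We construct coherent states in Section \ref{s4.1}, localize their periods in Section
\ref{s4.2}, and estimate the rank in Section \ref{s4.3}.

\subsection{Coherent states}\label{s4.1}

For $U\in\kg$, put
\begin{align}\label{4.1}
U_p=p^{-1/2}\big(\pi_p(U)-ip\la\xi_0,U\ra\big).
\end{align}
Let $\varrho$ be the irreducible unitary representation of the Heisenberg relations
$[\varrho(U),\varrho(U')]=i\la\xi_0,[U,U']\ra$ on the symplectic space
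$\kg/(\kt\oplus\ka)$.

\begin{lemma}\label{t4.2}
There are smooth unit vectors $v_p$ of $\pi_p$, on which $T$ acts by $\chi_p$, and a
Gaussian unit vector $v_\infty$ of $\varrho$, such that for all $U^1,\dots,U^n\in\kg$,
\begin{align}\label{4.2}
\la U^1_p\cdots U^n_pv_p,v_p\ra\longrightarrow
\la\varrho(U^1)\cdots\varrho(U^n)v_\infty,v_\infty\ra .
\end{align}
\end{lemma}

\begin{proof}
We first treat $M$. Let $w_p$ be a unit highest weight vector of weight $\chi_p$ in the
lowest $M\cap K$-type of $\delta_{\chi_p}$. For each positive root $\alpha$ of $\km$,
let $U_\alpha,U_\alpha'$ be an orthonormal basis of the corresponding real plane in
$\km$. In terms of Casimir operators,
\[
\Delta:=-\sum_\alpha\big(U_\alpha^2+U_\alpha'^2\big)
=2\Omega_{\km\cap\kk}-\Omega_\kt-\Omega_\km .
\]
Apply at most $n$ elements of $\km$ to $w_p$. In the space spanned by the resulting
vectors, the weights of $\kt$ and the highest weights of $\km\cap\kk$ are
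$p\lambda'+O(1)$, so $\Delta=O(p)$ there. Hence all products of operators
\eqref{4.1}, with $U\in\km$, are bounded on $w_p$. A product is $O(p^{-1/2})$ if one of
its factors comes from $\kt$. On $w_p$ itself, $\Delta$ has the eigenvalue
\[
2|\lambda_p+\rho_n|^2-|\lambda_p+\rho_n-\rho_c|^2-|\lambda_p|^2+O(1)
=p\sum_\alpha\la\lambda',\alpha\ra+O(1).
\]
For the right choice of sign, the commutation relation in each plane gives
\[
\|U_\alpha w_p\|^2+\|U_\alpha'w_p\|^2
=\|(U_\alpha\pm iU_\alpha')w_p\|^2+p\la\lambda',\alpha\ra+O(1).
\]
So $(U_\alpha\pm iU_\alpha')w_p=O(1)$. Also
$[U_p,U'_p]=i\la\xi_0,[U,U']\ra+p^{-1/2}[U,U']_p$. By normal ordering, the moments of
$w_p$ converge to those of the vacuum in the Fock representation of $\km/\kt$.

Now realize $\pi_p$ on $L^2(\bar N,\delta_{\chi_p})$, where $\bar N=\theta N$. An
element $U\in\kg$ acts by a polynomial vector field, plus the action through the
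inducing representation of the $(\km\oplus\ka)$-component of $\Ad(\bar n^{-1})U$. Use
the coordinate $\zeta=\sqrt p\,\log\bar n$. Up to polynomial terms of order $p^{-1/2}$,
\[
U_p=-\partial_{U_{\bar\kn}}-i\la\xi_0,[\zeta,U]\ra+(U_\km)_p ,
\]
where $U_{\bar\kn}$, $U_\km$ are the components of $U$ in the Lie algebras of $\bar N$,
$M$. The first two terms define a Schr\"odinger representation, since $\nu$ is regular.
Let $v_p$ be the normalized product of $w_p$ with a fixed $T$-invariant Gaussian in
$\zeta$. It is a smooth vector, and \eqref{4.2} follows.
\end{proof}

By \eqref{4.2}, for $g\in G$, $U\in\kg$ and all $n$,
\begin{align}\label{4.3}
\Big\|\Big(\frac{\pi_p(U)}{ip}-\la g\xi_0,U\ra\Big)^n\pi_p(g)v_p\Big\|
\leqslant C_n\,p^{-n/2}\,|\Ad(g^{-1})U|^n .
\end{align}
A Gaussian law is determined by its moments. So \eqref{4.2} also gives, locally
uniformly in $U$,
\begin{align}\label{4.4}
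e^{-i\sqrt p\la\xi_0,U\ra}\big\la\pi_p(e^{U/\sqrt p})v_p,v_p\big\ra
\longrightarrow\la e^{\varrho(U)}v_\infty,v_\infty\ra .
\end{align}

\subsection{Localization of the period}\label{s4.2}

Let $S\subset\mu^{-1}(0)$ be a finite disjoint union of small closed balls in slices to
the $H$-action, mapping injectively into $\mO_0'$. We can make $\vol(S)$ as close to
$\vol(\mO_0')$ as we wish. On each ball, the stabilizer in $H$ is a fixed finite group
$\Gamma$. Choose $g_x\in G$ smoothly in $x\in S$, with $g_x\xi_0=x$. Set
\begin{align}\label{4.5}
u_x=\pi_p(g_x)v_p,\qquad P_p(x,y)=\mP_{\pi_p}(u_x,u_y).
\end{align}
The group $g_x^{-1}\Gamma g_x$ lies in $T$, and $\chi_p$ is trivial on it. So $\Gamma$
fixes $u_x$.

The following estimate adapts an argument of Nelson-Venkatesh \cite{NV}.

\begin{lemma}\label{t4.3}
There is a compact subset of $H$ whose complement contributes $O(p^{-\infty})$ to
$P_p(x,y)$, uniformly on $S\times S$. For $h$ in this compact set and all $n$,
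\begin{align}\label{4.6}
|\la\pi_p(h)u_x,u_y\ra|\leqslant C_n\big(1+\sqrt p\,|hx-y|\big)^{-n}.
\end{align}
\end{lemma}

\begin{proof}
Let $U$ be a unit vector with $|\Ad(h^{-1})U|\leqslant C$. By \eqref{4.3}, the spectral
measures of $\pi_p(h)u_x$ and $u_y$ for the self-adjoint operator $\pi_p(U)/ip$ are
concentrated, on the scale $p^{-1/2}$, at $\la hx,U\ra$ and $\la y,U\ra$. Cutting the
spectrum at the midpoint, we get
\begin{align}\label{4.7}
|\la\pi_p(h)u_x,u_y\ra|\leqslant C_n\big(1+\sqrt p\,|\la hx-y,U\ra|\big)^{-n}.
\end{align}
This proves \eqref{4.6} on any compact set.

Write $h=e^{s\beta}k$, with $k\in K_H$, $s\geqslant0$, and $\beta\in\kp_H$ of norm $1$.
Since $H$ acts properly on the closed set $\mu^{-1}(0)$, the path $e^{-s\beta}y$ is
unbounded. So $y$ does not vanish on the sum of the positive eigenspaces of
$\operatorname{ad}\beta$. By compactness in $(y,\beta)$, we can find a unit vector $U$
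with $|\la y,U\ra|\geqslant c$ and $|\Ad(h^{-1})U|\leqslant e^{-cs}$. For large $s$ we get
$|\la hx-y,U\ra|\geqslant c/2$. So by \eqref{4.7}, the integrand is $O(p^{-\infty})$,
uniformly in $h$. By \eqref{1.2} and \eqref{4.3}, it is also at most $Cp^C\Xi(h)$.
Combining these bounds, it is $O(p^{-\infty})\Xi(h)^{1-\delta}$, and we apply \eqref{1.1}.
\end{proof}

\subsection{Proof of Theorem \ref{t4.1}}\label{s4.3}

By Lemma \ref{t4.3}, $P_p(x,y)=O(p^{-\infty})$ if $x,y$ lie in different balls. If they
lie in the same ball and $h$ is bounded, then
$|hx-y|\geqslant c\,(d(h,\Gamma)+|x-y|)$. Hence
\begin{align}\label{4.8}
p^{\frac12\dim H}|P_p(x,y)|\leqslant C_n\big(1+\sqrt p\,|x-y|\big)^{-n}.
\end{align}

Transport $\varrho$ and $v_\infty$ to $T_x\mO$ by $g_x$. Let $x$ be an interior point of
$S$, and let $y=x+\eta/\sqrt p$ in local coordinates, with $\eta\in T_xS$. Near $\Gamma$,
substitute $h\in e^{U/\sqrt p}\,\Gamma$ with $U\in\kh$. We have $\la x,U\ra=0$. So by
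\eqref{4.4} and the Campbell-Hausdorff formula, the integrand converges, up to a phase
independent of $U$, to $\la e^{\varrho(U)}v_\infty,e^{\varrho(\eta)}v_\infty\ra$. By
\eqref{4.6} and dominated convergence,
\begin{align}\label{4.9}
p^{\frac12\dim H}|P_p(x,y)|\longrightarrow
|\Gamma|\,\Big|\int_\kh\la e^{\varrho(U)}v_\infty,e^{\varrho(\eta)}v_\infty\ra\,dU\Big| .
\end{align}
For $\eta=0$ this holds without absolute values, uniformly on $S$.

The subspace $\kh\cdot x\subset T_x\mO$ is isotropic, and its symplectic reduction is
$T_xS$. Realize $\varrho$ on $L^2(\kh^*\times\R^d)$, with $\kh$ acting by multiplication.
Let $w_x\in L^2(\R^d)$ be the restriction of $v_\infty$ to $\{0\}\times\R^d$. It is not
zero, because a Gaussian vanishes nowhere. The integral in \eqref{4.9} is a fixed
positive multiple of $\la w_x,e^{\varrho_0(\eta)}w_x\ra$, where $\varrho_0$ is the
irreducible Heisenberg representation of $T_xS$. The orthogonality relations for
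$\varrho_0$ give
\begin{align}\label{4.10}
\int_{T_xS}\big|\la w_x,e^{\varrho_0(\eta)}w_x\ra\big|^2\,
\frac{(\omega/2\pi)^d}{d!}=\|w_x\|^4 .
\end{align}

In particular $P_p(x,x)>0$ for large $p$. Let $\Pi_p$ be the self-adjoint operator on
$L^2(S)$ with kernel $P_p(x,y)/\sqrt{P_p(x,x)P_p(y,y)}$. Its rank is at most
$\rk\mP_{\pi_p}$, which is finite by \eqref{3.5}. By \eqref{4.8}--\eqref{4.10},
\[
\tr\Pi_p=\vol(S),\qquad\tr\Pi_p^2=p^{-d}\big(\vol(S)+o(1)\big).
\]
The Cauchy-Schwarz inequality gives
\[
\rk\mP_{\pi_p}\geqslant\frac{(\tr\Pi_p)^2}{\tr\Pi_p^2}=p^d\big(\vol(S)+o(1)\big).
\]
Letting $\vol(S)$ tend to $\vol(\mO_0')$, we obtain Theorem \ref{t4.1}.

\section{Multiplicity formulas and branching laws}\label{s5}

\subsection{Proof of Theorems \ref{t0.1} and \ref{t0.2}}

Theorem \ref{t0.1}a) was proved in Section \ref{s2.3}, and the decomposition of
$L^2(G/H)$ is Proposition \ref{t1.1}. Fix a regular pair. By \eqref{3.5},
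$m_0\leqslant Q_0$. If the inequality were strict, $\mO_0$ would be nonempty, and Theorem
\ref{t3.4} would contradict \eqref{0.8}. So $m_0=Q_0$. Now $m_0$ is the multiplicity of
almost every representation of the series $\chi$, and it does not depend on the regular
pair. This proves Theorem \ref{t0.1}b) and \eqref{0.4}.

\subsection{Proof of Theorem \ref{t0.3}}

We apply Theorem \ref{t0.2} to the diagonal subgroup $H\subset G\times H$. Condition
\eqref{0.1} becomes $|\kg^\C|_\beta>|\kh^\C|_\beta$. It says that $\kh^\C$ acts faithfully
on its orthogonal complement in $\kg^\C$. This is true, because the kernel of this action
is an ideal of $\kg^\C$ defined over $\R$.

The orbit of $\pi\otimes\bar\sigma$ is $\mO_\pi\times(-\mO_\sigma)$. An element of its
asymptotic cone which vanishes on the diagonal has the form $(\xi,-\pr\xi)$, with
$\xi\in\As(\mO_\pi)$ and $\pr\xi$ nilpotent. The same applies to the other orbits
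\eqref{0.3} of the two series. So the Fundamental Assumption holds for the product of
the given series of $G$ with any series of $H$.

Finally, $(G\times H)/H=G$, and the Plancherel formula gives
\[
L^2(G)\simeq\int^\oplus\pi\otimes\overline{\pi|_H}\,d\pi
\]
as a representation of $G\times H$. Comparing with Theorem \ref{t0.2}, and using the
uniqueness of direct integral decompositions, we get \eqref{0.6}.

\subsection{Proof of Corollary \ref{t0.4}}

It is enough to prove the following lemma, and to apply it to $G/H$ and to $(G\times H)/H$.

\begin{lemma}\label{t5.1}
If $G/H$ is real spherical, every nilpotent element of $\kh^\perp$ has $0$ in the closure
of its $H$-orbit.
\end{lemma}

\begin{proof}
Let $P$ be a minimal parabolic subgroup. Then $H$ has finitely many orbits on $G/P$
\cite{KS}. The zero set $\mathcal Z\subset T^*(G/P)$ of the moment map of $H$ is the union
of their conormal bundles. The image of $\mathcal Z$ in $\kg^*$ is the set of nilpotent
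elements of $\kh^\perp$.

Let $f$ be a real homogeneous $H$-invariant polynomial on $\kg^*$ of positive degree,
pulled back to $T^*(G/P)$. Its Hamiltonian flow preserves $\mathcal Z$. A dense open subset
of $\mathcal Z$ is a conic Lagrangian submanifold, so $df$ restricts to zero on it. By
homogeneity, $f=0$ on $\mathcal Z$. Thus the nilpotent elements of $\kh^\perp$ lie in the
null cone of $H^\C$, and the lemma follows from \cite{Bir}.
\end{proof}

\end{document}
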